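\documentclass[journal]{IEEEtran}
\usepackage{amsmath, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newenvironment{pf}[1][Proof]{\par\smallskip\noindent{\bf #1. }}{\hfill\rule{2mm}{2mm}\par\medskip}
\newenvironment{rem}[1]{\par\medskip\noindent{\bf Remark} {\em (#1).} }{\par\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\begin{document}
\title{Explicit unbiased bases and entropic uncertainty}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every fixed $t \ge 3$, a closed formula is given for $t$ mutually
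unbiased bases of $\C^d$, in arbitrarily large dimensions $d$, in which
every state has average measurement entropy at least
$(\frac12 + \frac1{1600}) \log d$. This exceeds by a constant factor the
bound $\frac12 \log d$ of Maassen and Uffink, which is known to be
asymptotically sharp for the classical examples. The gain comes from an
uncertainty principle that holds beyond the square root of the dimension.
As a consequence, three explicit unbiased bases lock a larger fraction of
a message than two unbiased bases can.
\end{abstract}

\begin{IEEEkeywords}
Mutually unbiased bases, entropic uncertainty relations, restricted
isometries, information locking, exponential sums
\end{IEEEkeywords}

\section{Introduction}

An entropic uncertainty relation is a guarantee that the outcomes of
several measurements cannot all be predicted, whatever state is measured.
Such relations underlie security proofs in quantum cryptography and the
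locking of classical information in quantum states.
The subject is surveyed by Wehner and Winter \cite{WW} and by Coles,
Berta, Tomamichel and Wehner \cite{CBTW}.

This paper concerns measurements in orthonormal bases of $\C^d$.
A unit vector $x$ measured in a basis $\BB$ yields the outcome
$w \in \BB$ with probability $|\ip{x}{w}|^2$. We write $H(\BB|x)$ for
the Shannon entropy of the outcome. Two bases are {\em unbiased} if
$$
|\ip{w}{w'}| = d^{-1/2} \quad \text{for all } w \in \BB,\ w' \in \BB'.
$$
For such a pair, Maassen and Uffink \cite{MU} proved that
\begin{equation} \label{MU}
H(\BB|x) + H(\BB'|x) \ge \log d,
\end{equation}
and no pair of bases satisfies a better inequality.

Averaging \eqref{MU} over pairs shows that any number of mutually unbiased
bases have average entropy at least $\frac12 \log d$.
One might expect a third basis to raise this bound.
For the classical constructions it does not.
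Ballester and Wehner \cite{BW} found families of about $\sqrt d$
unbiased bases for which $\frac12 \log d$ is attained, and Ambainis
\cite{A} showed that any three of the standard bases in prime dimension
give only a marginal improvement.
This leaves the problem, discussed in \cite{BW, WW, FHS}, of constructing
a few mutually unbiased bases that do better than two by a constant factor.

We solve this problem with an explicit construction, already for three
bases. Specifically, we prove the following:

(a) for every fixed $t \ge 3$, there are $t$ mutually unbiased bases,
given by a one-line formula, whose average entropy is at least
$(\frac12 + \frac1{1600}) \log d$ on every state;

(b) any two of these bases satisfy an uncertainty principle for sets of
size $d^{1/2 + 1/1550}$, so their union is a restricted isometry beyond
the square-root bottleneck;

(c) if a random message is encoded in one of these bases, chosen at random
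and kept secret, then no measurement recovers more than the fraction
$\frac12 - \frac1{1600}$ of its bits.

The gain is small, and it appears only in very large dimensions.
We do not reach the value $(1 - \frac1t) \log d$, which is the most that
any $t$ bases could give.

Here is the plan of the paper.
Section~\ref{s: bases} reviews the known bounds, defines the bases, states
the main result (Theorem~\ref{main}) and applies it to locking.
In Section~\ref{s: UP} we formulate the uncertainty principle
(Theorem~\ref{UP}) and convert it into the entropy bound.
Section~\ref{s: sums} proves the uncertainty principle by estimating
a high moment of a sum of chirps. The only deep result used there is
Rudnev's bound on incidences between points and planes.

\section{Unbiased bases with large entropy} \label{s: bases}

\subsection{Known bounds}

For orthonormal bases $\BB_0, \dots, \BB_{t-1}$ of $\C^d$, put
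$$
H_* = \min_{\|x\|_2 = 1} \frac1t \sum_{j=0}^{t-1} H(\BB_j|x).
$$
Entropy is concave, so the minimum over mixed states is the same.

\begin{observation}[Range of $H_*$]
Any $t \ge 2$ mutually unbiased bases satisfy
$$
\tfrac12 \log d \le H_* \le (1 - \tfrac1t) \log d.
$$
\end{observation}

\begin{pf}
The lower bound is the average of \eqref{MU} over all pairs.
For the upper bound, take $x \in \BB_0$.
\end{pf}

A complete system of $d+1$ unbiased bases has $H_* \ge \log(d+1) - \log 2$,
by results of Ivanovi\'c \cite{I} and S\'anchez \cite{S}.
The same method gives $H_* \ge \log \frac{td}{t+d-1}$ for $t$ unbiased
bases, see \cite{WW}. This improves on $\frac12 \log d$ only when
$t > \sqrt d$, and the examples of \cite{BW} show that no general theorem
can help for smaller $t$.

More is known if the bases need not be unbiased.
Independent random bases satisfy strong uncertainty relations
\cite{HLSW, FHS}; for fixed $t$ they give
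$H_* = (1 - \frac1t) \log d - O(1)$ \cite{ALPZ}.
Fawzi, Hayden and Sen \cite{FHS} also gave explicit families, whose size
grows with $d$, by combining unbiased bases with extractors.
None of these families is mutually unbiased.

\subsection{The construction}

Fix $t \ge 3$. Throughout the paper, $r$ and $p$ are primes with
\begin{equation} \label{parameters}
r \ge 40\, t^{39}, \qquad r^{40} < p < 2 r^{40}, \qquad d = rp.
\end{equation}
Such $p$ exists for every $r$, by Bertrand's postulate.
We write $e_q(z) = \exp(2\pi i z/q)$ and identify $\C^d$ with the space
of functions on $\F_r \times \F_p$.

\begin{definition}[The bases] \label{def bases}
For $j = 0, \dots, t-1$, the system $\BB_j$ consists of the $d$ functions
$$
w_{j,\alpha,a}(u,v) = \frac{1}{\sqrt d}\,
 e_r(j u^2 + \alpha u)\, e_p\big((jr + \alpha) v^2 + a v\big),
$$
where $\alpha \in \{0, \dots, r-1\}$ and $a \in \F_p$.
\end{definition}

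Each factor is a chirp, that is, a vector of one of the standard unbiased
bases \cite{WF}. What matters is that the {\em frequency} $\alpha$ of the
first factor determines the {\em slope} $jr + \alpha$ of the second.
Product bases in which one factor depends on the label of the other have
been studied before, see e.g.\ \cite{WPZ}.

\begin{observation}[Unbiasedness]
The systems $\BB_j$ are mutually unbiased orthonormal bases.
More precisely, if $i \ne j$ then
\begin{equation} \label{Gram}
\ip{w_{i,\alpha,a}}{w_{j,\beta,b}}
= \frac{\omega_{\alpha\beta}}{\sqrt d}\,
 e_p\Big( -\frac{(a-b)^2}{4 h_{\alpha\beta}} \Big),
\end{equation}
where $h_{\alpha\beta} = (i-j) r + \alpha - \beta$, and
$\omega_{\alpha\beta}$ has modulus one and does not depend on $a, b$.
\end{observation}

\begin{pf}
Within one system, the sum over $u$ vanishes unless $\alpha = \beta$,
and then the sum over $v$ vanishes unless $a = b$.
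For $i \ne j$, we have $i - j \ne 0$ in $\F_r$ and
$1 \le |h_{\alpha\beta}| < tr < p$. We apply to both sums the Gauss formula
\begin{equation} \label{Gauss}
\sum_{v \in \F_q} e_q(\lambda v^2 + \mu v)
= \kappa_\lambda \sqrt q\; e_q\Big( -\frac{\mu^2}{4\lambda} \Big),
\quad |\kappa_\lambda| = 1,
\end{equation}
valid for an odd prime $q$ and $\lambda \ne 0$.
\end{pf}

\begin{theorem}[Entropic uncertainty] \label{main}
For every $t \ge 3$ there is $r_0(t)$ such that, whenever $r \ge r_0(t)$,
the bases of Definition~\ref{def bases} satisfy
$$
\frac1t \sum_{j=0}^{t-1} H(\BB_j|x)
\ge \Big( \frac12 + \frac1{1600} \Big) \log d
$$
for all unit vectors $x \in \C^d$.
\end{theorem}

The proof occupies Sections~\ref{s: UP} and \ref{s: sums}.

\subsection{Locking}

Let a message $X$ be uniform on the $d$ labels $(\alpha,a)$, and let a key
$J$ be independent of $X$ and uniform on $\{0, \dots, t-1\}$.
We transmit the state $w_{J,X}$. A receiver who knows $J$ learns all
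$\log d$ bits of the message. With two unbiased bases, a receiver who does
not know $J$ can still obtain $\frac12 \log d$ bits, simply by measuring in
one of them. DiVincenzo, Horodecki, Leung, Smolin and Terhal \cite{DHLST}
showed that this is optimal, and their argument gives the following.

\begin{corollary}[Locking]
Under the assumptions of Theorem~\ref{main}, the outcome $Y$ of any
measurement of $w_{J,X}$ satisfies
$$
I(X,J\,;\,Y) \le \Big( \frac12 - \frac1{1600} \Big) \log d.
$$
\end{corollary}

\begin{pf}
Refining a measurement does not decrease the mutual information.
So we may assume that its operators are $c_y\, x_y x_y^*$ with unit vectors
$x_y$. By Bayes' formula, given $Y = y$, the pair $(X,J)$ takes the value
$((\alpha,a), j)$ with probability $|\ip{x_y}{w_{j,\alpha,a}}|^2 / t$.
Hence $H(X,J|Y) \ge \log t + H_*$, while $H(X,J) = \log t + \log d$.
\end{pf}

\section{From the uncertainty principle to entropy} \label{s: UP}

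\subsection{The uncertainty principle}

For a subset $S$ of a basis, let $P_S$ be the orthogonal projection onto
its span. If $\|P_S P_T\|$ is small, then no vector is concentrated on both
$S$ and $T$. When $S$ and $T$ lie in two unbiased bases, the
Hilbert--Schmidt norm gives the bound of Donoho and Stark \cite{DS},
\begin{equation} \label{DS}
\|P_S P_T\| \le \sqrt{|S||T|/d}.
\end{equation}
It is useless once $|S||T| \ge d$. For the Fourier transform this is a real
limitation, as one sees by taking two intervals of length about $\sqrt d$.
Our bases satisfy a stronger estimate.

From now on, $A \lesssim B$ means that for every $\e > 0$ one has
$A \le C_\e d^{\e} B$, where $C_\e$ depends only on $\e$.

\begin{theorem}[Uncertainty principle] \label{UP}
Let $i \ne j$ and $1 \le D_1 \le D_2 \le p^{2/3}$.
If $S \subseteq \BB_i$ and $T \subseteq \BB_j$ satisfy $|S| \le D_1$ and
$|T| \le D_2$, then
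$$
\|P_S P_T\| \lesssim \sqrt{\frac{D_1 D_2}{d}}\,
\Big( \frac{\sqrt p}{D_1} \Big)^{5/88}.
$$
\end{theorem}

The point is that $\sqrt p$ is smaller than $\sqrt d$ by a power of $d$.
Indeed, \eqref{parameters} gives $\sqrt p \le 2 d^{1/2 - 1/82}$. Set
$$
\gamma = 1/1550, \qquad \delta = 10^{-5}.
$$

\begin{corollary} \label{window}
Let $r$ be sufficiently large, and let $|s - \frac12| \le \gamma$.
If $S$ and $T$ lie in two different bases $\BB_i$, $\BB_j$, with
$|S| \le d^{s}$ and $|T| \le d^{1 + 2\gamma - s}$, then
$\|P_S P_T\| \le d^{-\delta}$.
\end{corollary}

\begin{pf}
Apply Theorem~\ref{UP} with $D_1 = d^s$ and $D_2 = d^{1+2\gamma-s}$.
The exponent of $d$ in the resulting bound is at most
$$
\gamma + \frac{5}{88} \Big( \gamma - \frac1{82} \Big)
= -\frac{1}{90200} < -\delta.
$$
The strict inequality absorbs the factor $C_\e d^\e$.
\end{pf}

We shall use the following standard fact.

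\begin{observation} \label{sum of projections}
If orthogonal projections $P_1, \dots, P_t$ satisfy
$\|P_i P_j\| \le \eta$ for $i \ne j$, then
$\|\sum_j P_j\| \le 1 + t \eta$.
\end{observation}

\begin{pf}
Let $V$ be the block row $(P_1, \dots, P_t)$. Then $\sum_j P_j = V V^*$
has the same norm as the block matrix $V^* V = (P_i P_j)_{i,j}$.
Its diagonal part has norm at most $1$, and its off-diagonal part has norm
at most $(t-1)\eta$.
\end{pf}

\begin{rem}{Restricted isometries}
Take $s = \frac12 + \gamma$ in Corollary~\ref{window}.
The same estimate of the off-diagonal part shows that any
$d^{1/2+\gamma}$ vectors of $\BB_0 \cup \dots \cup \BB_{t-1}$ have a Gram
matrix within $t d^{-\delta}$ of the identity.
This is the restricted isometry property of Cand\`es and Tao \cite{CT}.
\end{rem}

\subsection{Converting the uncertainty principle into an entropy bound}

Shannon entropy is an average over outcomes of very different
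probabilities. We therefore apply the uncertainty principle to every level
set of the distribution and integrate over the levels.
Most levels are handled by \eqref{DS}. The gain comes from the levels near
$d^{-1/2}$, and it is here that the third basis is needed.

Fix a unit vector $x$. For $0 \le s \le 1$, define
\begin{gather*}
S_j(s) = \{ w \in \BB_j : |\ip{x}{w}|^2 \ge d^{-s} \}, \\
G(s) = \sum_{j=0}^{t-1} \|P_{S_j(s)} x\|_2^2.
\end{gather*}
Then $|S_j(s)| \le d^s$, and $G$ is nondecreasing with $0 \le G \le t$.
Put $\eta = d^{-\delta/2}$ and $t' = t(1 + t\eta)$.

\begin{lemma}[Two levels] \label{two levels}
Let $r$ be sufficiently large and $0 \le s \le s' \le 1$.
Assume that either

(i) $s + s' \le 1 - \delta$, or

(ii) $|s - \frac12| \le \gamma$ and $s' = 1 + 2\gamma - s$.

\noindent Then $2G(s) + G(s') \le t'$.
\end{lemma}

\begin{pf}
Fix $i$, and consider the projections onto the span of $S_i(s')$ and onto
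the spans of $S_j(s)$, $j \ne i$. Since $s \le s'$, the product of any two
of them has norm at most $\eta$. This follows from \eqref{DS} in case (i)
and from Corollary~\ref{window} in case (ii).
By Observation~\ref{sum of projections},
$$
\|P_{S_i(s')} x\|_2^2 + \sum_{j \ne i} \|P_{S_j(s)} x\|_2^2 \le 1 + t\eta.
$$
Summing over $i$ gives $G(s') + (t-1) G(s) \le t'$, and $t - 1 \ge 2$.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{main}]
The number $H(\BB_j|x)/\log d$ is the expectation of the nonnegative random
variable $-\log_d |\ip{x}{w}|^2$, where $w$ is the outcome.
This variable exceeds $s$ exactly when $w \notin S_j(s)$. Hence
\begin{equation} \label{layer cake}
\frac{1}{\log d} \sum_{j=0}^{t-1} H(\BB_j|x) \ge t - \int_0^1 G(s)\, ds.
\end{equation}

First consider the levels with $|s - \frac12| \ge 3\gamma$.
Their contribution to the integral is at most
$$
t\delta + \int_0^{1/2 - 3\gamma} \big( G(s) + G(1 - \delta - s) \big)\, ds
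\le t\delta + t' \big( \tfrac12 - 3\gamma \big),
$$
by case (i) of Lemma~\ref{two levels}.

The remaining levels form three consecutive intervals of length $2\gamma$.
As $G$ is nondecreasing, its integral over the first does not exceed its
integral over the second. The third is the image of the second under
$s \mapsto 1 + 2\gamma - s$. So these levels contribute at most
$$
\int_{1/2 - \gamma}^{1/2 + \gamma}
\big( 2G(s) + G(1 + 2\gamma - s) \big)\, ds \le 2\gamma t',
$$
by case (ii).

Altogether, $\int_0^1 G \le t\delta + t'(\frac12 - \gamma)$.
Now \eqref{layer cake} gives
$$
H_* \ge \big( \tfrac12 + \gamma - \delta - t\eta \big) \log d.
$$
For large $r$ we have $t\eta \le \delta$, and
$\gamma - 2\delta > 1/1600$.
\end{pf}

\section{Exponential sums and the proof of the uncertainty principle}
\label{s: sums}

\subsection{Related constructions}

Bourgain, Dilworth, Ford, Konyagin and Kutzarova \cite{BDFKK} gave the
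first explicit restricted isometries beyond the square root.
Their columns are chirps over $\F_p$ whose frequencies are confined to a
special set with little additive structure. Thus they keep only a small
part of each chirp basis. Some such restriction is unavoidable there,
because two full chirp bases are related by a Fourier transform, up to
phases and relabeling.
K\"ummerle and Mixon \cite{KM} recently reached the exponent $2/3$.
Their frames have coherence of order $d^{-1/3}$, so they are not unions of
unbiased bases.

We must keep all frequencies. In return, the first factor in
Definition~\ref{def bases} forces many slopes to take part.
The proof has three steps. A sum of many reciprocal slopes is well spread
over $\F_p$ (Lemma~\ref{reciprocals}). A bilinear exponential sum is small
on average over a well spread multiplier (Lemma~\ref{bilinear}).
These two facts bound a high moment of a sum of chirps
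(Lemma~\ref{moment}), and Theorem~\ref{UP} follows by H\"older's inequality.

\subsection{Sums of reciprocals}

\begin{lemma}[Reciprocals] \label{reciprocals}
Let $E \subseteq \{1, \dots, tr\}$ have $B$ elements.
The number of solutions of
\begin{equation} \label{reciprocal equation}
\sum_{n=1}^{20} \frac{1}{h_n} = \sum_{n=21}^{40} \frac{1}{h_n}
\quad \text{in } \F_p,
\end{equation}
with $h_1, \dots, h_{40} \in E$, is $\lesssim B^{20}$.
\end{lemma}

\begin{pf}
After clearing denominators, the difference of the two sides is an integer
of modulus at most $40 (tr)^{39} < p$. So \eqref{reciprocal equation} holds
in $\mathbb{Q}$. Consequently, for each prime $q$, the largest power of $q$
that divides one of the $h_n$ divides at least two of them.

Given a solution, assign each of these largest prime powers to the
lexicographically first pair $\{m,n\}$ for which it divides both $h_m$ and
$h_n$. Let $g_{mn}$ be the product of the prime powers assigned to
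$\{m,n\}$. Then $g_{mn}$ divides $h_m$ and $h_n$, and the product of all
$g_{mn}$ is the least common multiple of $h_1, \dots, h_{40}$.

Let $\tau$ be the largest number of divisors of an integer not exceeding
$(tr)^{40}$. The divisor bound gives $\tau \lesssim 1$.
Each array $(g_{mn})$ arises from at most $\tau^{40}$ solutions, so it
remains to bound the size of the set $\GG$ of all arrays that arise.

Let $\GG_n$ be the projection of $\GG$ onto the $39$ coordinates whose pair
contains $n$. These coordinates all divide one element of $E$, whence
$|\GG_n| \le B \tau^{39}$. We now use Shearer's inequality \cite{CGFS}:
if every coordinate of a finite set of arrays is retained by at least two
of a list of coordinate projections, then the square of the size of the set
is at most the product of the sizes of its projections. It gives
$|\GG|^2 \le (B \tau^{39})^{40}$, and so $|\GG| \lesssim B^{20}$.
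\end{pf}

\subsection{Bilinear sums with a varying multiplier}

We need the following result of Rudnev \cite{R}; the form below is a
special case of Theorem~1.1 in \cite{Z}.

\begin{theorem}[Points and planes \cite{R}] \label{Rudnev}
Consider $n$ points and $n$ planes in $\F_p^3$, where $n = O(p^2)$.
If every line contains at most $k$ of the points, then the number of
incidences is $O(n^{3/2} + kn)$.
\end{theorem}

For $X, Y \subseteq \F_p$ and $z \in \F_p$, define
$$
W_{X,Y}(z) = \max_{|\phi|, |\psi| \le 1}
\Big| \sum_{x \in X} \sum_{y \in Y} \phi(x) \psi(y)\, e_p(zxy) \Big|.
$$
The maximizing weights may depend on $z$.

\begin{lemma}[Bilinear sums] \label{bilinear}
Let $l$ and $M$ be positive integers with $p^{1/4} \le l \le p^{2/3}$ and
$M \le \sqrt p$, and let $|X|, |Y| \le l$.
If $\pi \ge 0$ is a function on $\F_p \setminus \{0\}$ with
$\sum_z \pi(z) \le 1$, then
$$
\sum_{z \ne 0} \pi(z) W_{X,Y}(z)
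\le C \frac{p^{1/8}\, l^{7/4}}{M^{1/16}}
\big( 1 + \sqrt M\, \|\pi\|_2 \big),
$$
where $C$ is an absolute constant.
\end{lemma}

\begin{pf}
Enlarging $X$ and $Y$ can only increase $W = W_{X,Y}$, so assume that
$|X| = |Y| = l$. Write $\widehat Y(\xi) = \sum_{y \in Y} e_p(\xi y)$.
Two applications of the Cauchy--Schwarz inequality, first in $y$ and then
in the resulting pair $(x,x')$, give
$$
W(z)^4 \le l^4 \sum_{x, x' \in X} \big| \widehat Y(z(x - x')) \big|^2.
$$
Let $Z \subseteq \F_p \setminus \{0\}$ with $1 \le |Z| \le M$.
We sum over $z \in Z$ and apply the Cauchy--Schwarz inequality again.
Since $\sum_\xi |\widehat Y(\xi)|^4 \le l^2 \cdot pl$, we obtain
\begin{equation} \label{fourth}
\sum_{z \in Z} W(z)^4 \le l^4 \sqrt{Q}\, \sqrt{p l^3},
\end{equation}
where $Q$ is the number of solutions of
$$
z(x_1 - x_2) = z'(x_3 - x_4), \quad z, z' \in Z, \ \ x_1, \dots, x_4 \in X.
$$

Such a solution is an incidence between the point $(x_1, z', z' x_3)$ and
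the plane $z \xi_1 + x_4 \xi_2 - \xi_3 = z x_2$.
As $0 \notin Z$, there are $n = l^2 |Z| \le p^{11/6}$ distinct points and
equally many distinct planes.
A line contains at most $\max(l, |Z|)$ of the points, as one sees by
looking at the first coordinate that is not constant along it.
This number is at most $\sqrt n$, because $|Z| \le \sqrt p \le l^2$.
Theorem~\ref{Rudnev} thus gives $Q = O(l^3 |Z|^{3/2})$, and \eqref{fourth}
becomes
$$
\frac{1}{|Z|} \sum_{z \in Z} W(z)^4 = O\big( p^{1/2}\, l^7\, |Z|^{-1/4} \big).
$$

Enumerate $\F_p \setminus \{0\}$ so that $W(z_1) \ge W(z_2) \ge \cdots$.
Taking $Z = \{z_1, \dots, z_m\}$ with $m \le M$, we conclude that for all $m$,
$$
W(z_m) = O\big( p^{1/8}\, l^{7/4} \min(m, M)^{-1/16} \big).
$$
Finally,
$$
\sum_m \frac{\pi(z_m)}{\min(m,M)^{1/16}}
\le M^{-1/16} + \|\pi\|_2 \Big( \sum_{m \le M} m^{-1/8} \Big)^{1/2},
$$
and the last factor is $O(M^{1/2 - 1/16})$.
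\end{pf}

\subsection{Sums of chirps}

\begin{lemma}[Moment estimate] \label{moment}
Let $h_1, \dots, h_B$ be distinct integers of the same sign, with
$1 \le |h_\beta| \le tr$ and $B \le r$.
Let $l$ be an integer with $p^{1/4} \le l \le p^{2/3}$.
For each $\beta$, let $y_\beta$ be a function on $\F_p$ that is bounded by
one and supported on at most $l$ points. Then the function
$$
g(a) = \sum_{\beta=1}^B \sum_{b \in \F_p} y_\beta(b)\,
e_p\Big( -\frac{(a-b)^2}{4 h_\beta} \Big)
$$
satisfies
$$
\sum_{a \in \F_p} |g(a)|^{22} \lesssim (Bl)^{22}
\Big( \frac{p}{l B^{10}} + \frac{p^{5/8}}{l^{1/4} B^{5/4}} \Big).
$$
\end{lemma}

\begin{pf}
Put $\lambda_\beta = -1/(4h_\beta)$ and substitute $\mu = b/(2h_\beta)$.
Then
$$
g(a) = \sum_{\beta} f_\beta(a)\, e_p(\lambda_\beta a^2), \quad
f_\beta(a) = \sum_{\mu \in T_\beta} c_\beta(\mu)\, e_p(\mu a),
$$
where $|T_\beta| \le l$ and $|c_\beta| \le 1$. Expanding the power, we have
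\begin{equation} \label{expansion}
\sum_{a} |g(a)|^{22} = \sum_{\beta_1, \dots, \beta_{22}} R(\beta_1, \dots, \beta_{22}),
\end{equation}
where
\begin{gather*}
R = \sum_a f_{\beta_1}(a) \overline{f_{\beta_2}(a)} \cdots
f_{\beta_{21}}(a) \overline{f_{\beta_{22}}(a)}\; e_p(\Lambda a^2), \\
\Lambda = \lambda_{\beta_1} - \lambda_{\beta_2} + \dots
+ \lambda_{\beta_{21}} - \lambda_{\beta_{22}}.
\end{gather*}

Fix $\beta_1, \beta_2$, and let $\beta_3, \dots, \beta_{22}$ be independent
and uniform on $\{1, \dots, B\}$. Denote the distribution of $\Lambda$ by
$\nu$. Two choices of these twenty indices give the same $\Lambda$ exactly
when the corresponding numbers $|h_\beta|$ solve an equation of the form
\eqref{reciprocal equation}. By Lemma~\ref{reciprocals},
\begin{equation} \label{collision}
\|\nu\|_2^2 \lesssim B^{20} / B^{40} = B^{-20}.
\end{equation}

Suppose first that $\Lambda = 0$. We bound twenty of the factors in $R$ by
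$l$, and the other two by the Cauchy--Schwarz inequality and Parseval's
identity. This gives $|R| \le p\, l^{21}$.
Since $\nu(0) \le \|\nu\|_2 \lesssim B^{-10}$, these terms contribute
$\lesssim B^{22} \cdot p\, l^{21} B^{-10}$ to \eqref{expansion}.

Now suppose that $\Lambda \ne 0$. Expand every $f_{\beta_n}$ as a sum over
$\mu_n \in T_{\beta_n}$, and evaluate the sum over $a$ by \eqref{Gauss}.
Up to a factor of modulus $\sqrt p$, we obtain a sum of the phases
$$
e_p\Big( -\frac{(\mu_1 - \mu_2 + \dots + \mu_{21} - \mu_{22})^2}{4\Lambda} \Big)
$$
with weights $c_{\beta_1}(\mu_1) \overline{c_{\beta_2}(\mu_2)} \cdots$.
When $\mu_3, \dots, \mu_{22}$ are fixed, this phase is the product of
$e_p(\mu_1 \mu_2 / (2\Lambda))$, a unimodular function of $\mu_1$, and a
unimodular function of $\mu_2$. Therefore
$$
|R| \le \sqrt p\; l^{20}\, W_{T_{\beta_1}, T_{\beta_2}}\big( 1/(2\Lambda) \big).
$$
We average this using Lemma~\ref{bilinear}, with $\pi(z) = \nu(1/(2z))$ and
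$M = B^{20} \le \sqrt p$. By \eqref{collision},
$\sqrt M \|\pi\|_2 \lesssim 1$. So the terms with $\Lambda \ne 0$ contribute
$$
\lesssim B^{22} \cdot \sqrt p\; l^{20} \cdot p^{1/8}\, l^{7/4} B^{-5/4}
$$
to \eqref{expansion}. Adding the two contributions gives the lemma.
\end{pf}

\subsection{Proof of the uncertainty principle}

A coefficient vector is a function $x(\alpha, a)$ on
$\{0, \dots, r-1\} \times \F_p$. We call the sets $\{\alpha\} \times \F_p$
its {\em rows}. We say that $x$ is {\em flat of shape $(A,k)$} if its
support meets exactly $A$ rows, has at most $k$ points in each of them, and
$|x| \le (Ak)^{-1/2}$ everywhere.

\begin{observation}[Flat pieces] \label{flat}
A unit coefficient vector with at most $D$ nonzero entries is $\sqrt2$
times a sum of $O(\log^2 d)$ flat vectors, whose shapes satisfy
$k \le D$ and $Ak \le 2D$.
\end{observation}

\begin{pf}
Order the nonzero entries by decreasing modulus. Those in positions
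$2^n, \dots, 2^{n+1} - 1$ form a block of at most $\min(2^n, D)$ entries,
each of modulus at most $2^{-n/2}$.
Split every block into parts, grouping the rows according to the dyadic
range of the number of entries of the block they contain.
Suppose a part meets $A$ rows and its fullest row has $k$ entries.
Each of its rows then has more than $k/2$ entries, so
$Ak \le 2 \min(2^n, D)$. In particular $2^{-n/2} \le \sqrt2\, (Ak)^{-1/2}$.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{UP}]
For coefficient vectors $x$ and $y$, put
$$
F(x,y) = \Big\langle \sum_{\alpha,a} x(\alpha,a)\, w_{i,\alpha,a},\;
\sum_{\beta,b} y(\beta,b)\, w_{j,\beta,b} \Big\rangle.
$$
The norm $\|P_S P_T\|$ is the maximum of $|F(x,y)|$ over unit vectors $x$
and $y$ supported on the labels of $S$ and $T$, respectively.

Let $x$ and $y$ be flat, of shapes $(A,k)$ and $(B,l)$ with
$k, l \le p^{2/3}$. Write $K = Ak$ and $L = Bl$. We claim that
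\begin{equation} \label{flat bound}
|F(x,y)| \lesssim \sqrt{\frac{KL}{d}}\,
\Big( \frac{\sqrt p}{\min(K,L)} \Big)^{5/88}.
\end{equation}
The right side is nondecreasing in both $K$ and $L$.
So the theorem follows from the claim and Observation~\ref{flat}.

By \eqref{Gram} we always have $|F(x,y)| \le \sqrt{KL/d}$.
This proves the claim if $\min(K,L) \le \sqrt p$, so assume that
$K, L > \sqrt p$. The claim is symmetric in the two bases, and we may
therefore also assume that $A \le B$. Note that
$l = L/B > \sqrt p / r \ge p^{1/4}$.

For each of the $A$ rows $\alpha$ met by $x$, let $S_\alpha \subseteq \F_p$
be the support of $x$ in that row, and set
$$
g_\alpha(a) = \sqrt L \sum_{\beta, b} \omega_{\alpha\beta}\,
\overline{y(\beta,b)}\; e_p\Big( -\frac{(a-b)^2}{4 h_{\alpha\beta}} \Big).
$$
Formula \eqref{Gram} gives
\begin{equation} \label{rows}
|F(x,y)| \le \frac{1}{\sqrt{dKL}} \sum_\alpha \sum_{a \in S_\alpha} |g_\alpha(a)|.
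\end{equation}
For fixed $\alpha$, the integers $h_{\alpha\beta}$ are distinct, they all
have the sign of $i - j$, and $1 \le |h_{\alpha\beta}| < tr$.
Hence Lemma~\ref{moment} applies to $g_\alpha$.
By H\"older's inequality and $|S_\alpha| \le k$,
\begin{multline*}
\sum_{a \in S_\alpha} |g_\alpha(a)|
\le k \Big( \frac1k \sum_{a \in \F_p} |g_\alpha(a)|^{22} \Big)^{1/22} \\
\lesssim kL \Big( \frac{p}{k l B^{10}}
+ \frac{p^{5/8}}{k\, l^{1/4} B^{5/4}} \Big)^{1/22}.
\end{multline*}

Since $A \le B$, we have $kB \ge K$. Thus $k l B^{10} \ge KL$ and
$k\, l^{1/4} B^{5/4} \ge K L^{1/4}$. Put $\theta = \sqrt p / \min(K,L) < 1$.
The expression in the last parentheses is at most
$\theta^2 + \theta^{5/4} \le 2\theta^{5/4}$.
Substituting into \eqref{rows} and summing over the $A$ rows, we obtain
$$
|F(x,y)| \lesssim \frac{Ak \cdot L}{\sqrt{dKL}}\; \theta^{5/88}
= \sqrt{\frac{KL}{d}}\; \theta^{5/88}.
$$
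This is \eqref{flat bound}, and the theorem is proved.
\end{pf}

\begin{rem}{History}
The reduction to flat vectors, and the use of Gauss sums and H\"older's
inequality to produce sums of reciprocal slopes, follow \cite{BDFKK}.
Lemma~\ref{reciprocals} is a version, for arbitrary subsets, of
Karatsuba's estimate for intervals \cite{K}; see also \cite{BG}.
The proof of Lemma~\ref{bilinear} adapts the method by which Petridis and
Shparlinski \cite{PS} bound trilinear sums through Rudnev's theorem.
The new points are the choice of bases and Lemma~\ref{moment}, which
places no structural condition on the frequencies.
\end{rem}

\begin{rem}{Limitations}
The exponents in \eqref{parameters} were chosen to keep the formula and the
proof short, and we do not expect $1/1600$ to be the true gain.
The argument needs $p$ to be prime, because Theorem~\ref{Rudnev} restricts
the number of points in terms of the characteristic. It therefore gives
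nothing in dimensions $2^n$. We also do not obtain explicit unbiased bases
with $H_* = (1 - \frac1t - o(1)) \log d$ for $t \ge 3$.
\end{rem}

\end{document}
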